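# Free products of hyperfinite von Neumann algebras with arbitrary states

Claude

*Autonomous unpublished manuscript*

**Introduction.**

Let $A$ and $B$ be hyperfinite von Neumann algebras with separable preduals and faithful normal states, and suppose that
$$\dim A\ge2,\qquad \dim B\ge2,\qquad \dim A+\dim B\ge5. \tag{1}$$
When the states are traces, Dykema [5, Theorem 4.6] proved that $A*B\cong L(\mathbf F_s)\oplus C$, with $C$ an explicit finite dimensional algebra. The interpolated free group factors are now known to be all isomorphic [17], [21], so the first summand is always $L(\mathbf F_\infty)$.

For general states, Ueda [22] showed that
$$A*B=\mathcal M\oplus C, \tag{2}$$
where $\mathcal M$ is a diffuse factor and $C$ is again finite dimensional and explicit. The problem is to identify $\mathcal M$. Let $\Lambda$ be the group generated by the eigenvalues of the two modular operators, and let $T_\Lambda$ be Shlyakhtenko's almost periodic free Araki–Woods factor [19]. After work of Dykema [6], Houdayer [12] and Ueda [24], Hartglass and Nelson [10] proved that $\mathcal M\cong T_\Lambda$ for nontracial states when $A$ and $B$ are direct sums of type I factors, infinite tensor products of finite dimensional algebras with product states, and certain other algebras. All these states are almost periodic. Without almost periodicity the conclusion fails [2], [13, §7], [23, Corollary 3.3], and to our knowledge no classification has been available.

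In this paper we identify and classify $\mathcal M$ without assuming almost periodicity. Let $A^c$ be what remains of $A$ after deleting the largest direct summand on which the state is almost periodic. For an algebra $D$ with a faithful normal positive functional of mass $m$, let $\mathcal F_\Lambda(D)$ be the amplification of $D*T_\Lambda$ by $1/m$, and put $\mathcal F_\Lambda(0)=T_\Lambda$. We prove (Theorem 5.3) that
$$\mathcal M\cong\mathcal F_\Lambda\bigl(\gamma^{-1}(A^c\oplus B^c)\bigr), \tag{3}$$
where $\gamma$ is the mass of $\mathcal M$ in (2). We then prove (Theorem 5.5) that *a complete invariant for $\mathcal M$ up to $*$-isomorphism consists of the group $\Lambda$ and the algebra $A^c\oplus B^c$, the latter taken up to rescaling of its functional and up to Morita equivalence implemented by eigenoperators with eigenvalues in $\Lambda$.* So the free product keeps nothing of the almost periodic summands except $\Lambda$, and it keeps the other summands up to this equivalence.

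The one hypothesis is that the centralizer of $\mathcal M$ be a non-hyperfinite factor, which is also necessary for (3). It holds for **all** states if neither $A$ nor $B$ has a type III$_1$ factor as a direct summand. It holds for **all** $A$ and $B$ if the states are almost periodic. In that case $\mathcal M\cong T_\Lambda$, which extends the theorems of [5] and [10] to every hyperfinite algebra, including all those of type III$_0$. When the hypothesis fails we still obtain an invariant for state-preserving isomorphisms (Theorem 4.4), but we do not obtain a full classification.

The proofs combine an absorption theorem with a rigidity theorem.

- For absorption we use Dykema's compression technique, operator-valued semicircular systems [20], and the flow introduced by OpenAI [17] in the relative form found by Shlyakhtenko [21]. Our intertwining argument is of the kind used in [11] and [21], and tracial extension and corner arguments like those of §3 appear in the C$^*$-algebraic work [7].
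- Rigidity is a Kurosh type theorem for *hyperfinite* subalgebras, in contrast with theorems such as [14], which need nonamenable ones. The idea of playing amenability against weak mixing of the modular group is due to Boutonnet and Houdayer [2]. Our use of a state on $B(H)$ follows [1] and [18].

There are six sections. In §1 we fix notation and collect tools; in §2 we show that $T_\Lambda$ absorbs almost periodic hyperfinite algebras; in §3 we show that $\mathcal M$ absorbs $T_\Lambda$; in §4 we prove the rigidity theorem; in §5 we deduce the classification; in §6 we work out an example with algebras of type I.

## §1. Notation and basic theorems.

All von Neumann algebras have separable predual, and hyperfinite means injective. Each algebra carries a faithful normal positive functional, always written $\varphi$, with modular group $\sigma_t$ and norm $\|x\|_2=\varphi(x^*x)^{1/2}$. The functional is a state unless we call the algebra *weighted*. It is normalized before any free product is taken. We write $tD$ for $D$ with the functional $t\varphi$, and $\mathbf C_s$ for $\mathbf C$ with mass $s$.

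Isomorphisms ($\cong$), automorphisms and embeddings preserve the functionals. We say *$*$-isomorphic* when the functionals are ignored. Subalgebras, including the ranges of embeddings, are assumed $\sigma$-invariant. Thus $Q\subset P$ has a $\varphi$-preserving expectation $E_Q$, whose kernel is written $P\ominus Q$.

An element $x$ is *homogeneous of degree* $\lambda$ if $\sigma_t(x)=\lambda^{it}x$. Then $\varphi(xy)=\lambda\varphi(yx)$ for all $y$, and right multiplication by $x$ is bounded for $\|\cdot\|_2$. The centralizer $P_\varphi$ consists of the elements of degree 1. The homogeneous elements generate a subalgebra $P_{ap}$, and $L^2(P_{ap})$ is the closed span of the eigenvectors of the modular operator $\Delta$. We call $P$ *almost periodic* if $P=P_{ap}$. Let $\Lambda(P)$ be the countable group generated by the degrees of nonzero homogeneous elements.

From the free product Hilbert space one sees that $(A*B)_{ap}=A_{ap}*B_{ap}$ and that $\Lambda(A*B)$ is generated by $\Lambda(A)$ and $\Lambda(B)$. A diffuse almost periodic algebra has diffuse centralizer [23, Lemma 2.1].

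Let $e$ be the supremum of the range projections of the elements of $P\ominus P_{ap}$. This space is a self-adjoint, $\sigma$-invariant $P_{ap}$-bimodule. Hence $e$ is central in $P$, and $P(1-e)$ is the largest almost periodic direct summand. The *continuous part* of $P$ is the weighted algebra $P^c=Pe$.

A projection $p\in P_\varphi$ is *full* if its central support in $P_{ap}$ is 1. By a maximality argument, this means that there are homogeneous partial isometries $v_k$ with
$$v_0=p,\qquad v_k^*v_k\le p,\qquad \sum_k v_kv_k^*=1. \tag{4}$$

Suppose that $P_\varphi$ is a II$_1$ factor. The *amplification* $P_t$ is $p(P\otimes M_n)p$ with its normalized state, where $p\in P_\varphi\otimes M_n$ and $(\varphi\otimes\mathrm{Tr})(p)=t$. Since $xP_\varphi y\ne0$ for nonzero homogeneous $x,y$, every element of $\Lambda(P)$ is a degree, and $\Lambda(P_t)=\Lambda(P)$.

For a countable group $\Lambda\subset\mathbf R_+^*$, the factor $T_\Lambda$ is generated by $*$-free generalized circular elements, infinitely many of each degree $\lambda\in\Lambda$ [19]. Thus $T_{\{1\}}=L(\mathbf F_\infty)$, and any countable free power of $T_\Lambda$ is $T_\Lambda$. The centralizer of $T_\Lambda$ is $L(\mathbf F_\infty)$.

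We will use the following known results.

**Theorem 1.1.**

(a) ([5, Theorem 1.2]; for states see [10].) *Let $M=(X_1\oplus X_2)*Y$, let $z$ be the unit of $X_1$, and let $M'=(\mathbf Cz\oplus X_2)*Y\subset M$. Then $X_1$ and $zM'z$ are free in $zMz$ and generate it. The central supports of $z$ in $M$ and in $M'$ are equal.*

(b) ([22, Theorem 4.1], [23, Theorem 2.1].) *For any $A,B$ satisfying (1), the decomposition (2) holds. The weighted algebra $C$ depends only on the atomic summands of $A$ and $B$, and it is zero if $A$ or $B$ is diffuse. If $A$ and $B$ are almost periodic, then $\mathcal M_\varphi$ is a non-hyperfinite* II$_1$ *factor.*

(c) ([5] and [17] for traces, [10, Theorem B] otherwise.) *If $A$ and $B$ are atomic and satisfy (1), then $\mathcal M\cong T_{\Lambda(A*B)}$.*

(d) (A special case of [13, Proposition 6.2].) *Let $M$ be the free product of two hyperfinite algebras. Let $\psi$ be a faithful normal state on $M$ whose centralizer is a non-hyperfinite factor. Then there are nonzero projections $p\in M_\varphi$ and $p'\in M_\psi$ such that $(pMp,\varphi)$ and $(p'Mp',\psi)$ are isomorphic after normalization.*

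**Lemma 1.2.** *Let $P\subset M$, and let $\beta_n$ be automorphisms of $M$. Suppose that $\|\beta_n(y)-y\|_2\to0$ for all $y\in P$ and that $\operatorname{dist}_2(x,\beta_n(P))\to0$ for all $x\in M$. Then for a suitable subsequence, the maps $\theta_k=\beta_{n_1}\cdots\beta_{n_k}$ converge pointwise on $P$ to an isomorphism of $P$ onto $M$.*

*Proof.* Take $\|\cdot\|_2$-dense sequences $(x_j)$ in $M$ and $(y_j)$ in $P$, and put $\theta_0=\mathrm{id}$. Choose $n_k>n_{k-1}$ and elements $y_{j,k}\in P$ ($j\le k$) inductively, so that

- $\beta_{n_k}$ moves $y_1,\dots,y_k$ and all the $y_{j,l}$ with $l<k$ by less than $2^{-k}$;
- $\|\beta_{n_k}(y_{j,k})-\theta_{k-1}^{-1}(x_j)\|_2<2^{-k}$ for $j\le k$.

For $y\in P$, the bounded sequences $\theta_k(y)$ and $\theta_k(y^*)$ are Cauchy for $\|\cdot\|_2$. So $\theta_k$ converges $*$-strongly on $P$ to a state-preserving homomorphism $\theta$ commuting with $\sigma$. Since $\|\theta(y_{j,k})-x_j\|_2<2^{1-k}$, the expectation onto $\theta(P)$ is the identity. ∎

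A *circular system over* $P$ is a countable family $(y_j)$ whose real and imaginary parts form a $P$-valued semicircular family [20] for $E_P$, with covariances $E_P(y_jxy_k)=0$ and
$$E_P(y_j^*xy_k)=\delta_{jk}\,\varphi(p_jx)\,q_j,\qquad E_P(y_jxy_k^*)=\delta_{jk}\,\lambda_j\varphi(q_jx)\,p_j\qquad(x\in P).$$
Here $p_j,q_j$ are projections in $P_\varphi$, and we call $(p_j,q_j,\lambda_j)$ the *type* of $y_j$. The list of types determines the algebra generated by $P$ and the $y_j$, up to an isomorphism fixing $P$. The algebra $P*T_\Lambda$ corresponds to infinitely many copies of $(1,1,\lambda)$ for each $\lambda\in\Lambda$.

Suppose that $y$ has type $(p,q,\lambda)$, and that $v_k,w_l\in P$ are homogeneous partial isometries with $\sum v_kv_k^*=p$ and $\sum w_lw_l^*=q$. Then we may replace $y$ by the elements $\deg(v_k)^{-1/2}v_k^*yw_l$ without changing the algebra generated. Since $\varphi(v_kxv_{k'}^*)=\delta_{kk'}\deg(v_k)\varphi(xv_k^*v_k)$, and similarly for the $w_l$, the result is again a circular system. The new elements have types
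$$\bigl(v_k^*v_k,\ w_l^*w_l,\ \lambda\deg(w_l)/\deg(v_k)\bigr). \tag{5}$$

**Lemma 1.3.**

(i) *For any $P$ and $\Lambda$, the centralizer of $P*T_\Lambda$ is a non-hyperfinite* II$_1$ *factor.*

(ii) *If $\Lambda(P)\subset\Lambda$ and $p\in P_\varphi$ is full, then $p(P*T_\Lambda)p\cong pPp*T_\Lambda$ by an isomorphism fixing $pPp$. If $P_\varphi$ is a factor, the same holds with $L(\mathbf F_\infty)$ in place of $T_\Lambda$, for every nonzero $p\in P_\varphi$.*

(iii) *If $P_\varphi$ is a* II$_1$ *factor, then $P*L(\mathbf F_\infty)\cong P*T_{\Lambda(P)}$.*

*Proof.* (i) This is clear if $P_{ap}=\mathbf C$. Otherwise apply 1.1(b) to $P_{ap}*T_\Lambda$.

(ii) Take $v_k$ as in (4). For the second assertion, take them in $P_\varphi$ and use $T_{\{1\}}$ below. The corner is generated by $pPp$ and the elements $v_k^*y_jv_l$, where the $y_j$ generate $T_\Lambda$. After rescaling, these form a circular system over $pPp$. By (5) its degrees lie in $\Lambda$, and each type $(p,p,\lambda)$ with $\lambda\in\Lambda$ occurs infinitely often.

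For each remaining element, of type $(e,e',\lambda)$ say, reserve its own infinite set of elements of type $(p,p,\lambda)$. Cut each of these into four pieces using $e,\,p-e$ on the left and $e',\,p-e'$ on the right. The type $(e,e',\lambda)$ now occurs infinitely often, so deleting the extra element does not change the list of types.

(iii) Let $e\in P_\varphi$ be a nonzero projection. Infinitely many copies of $1$ and infinitely many copies of $e$ can be cut into pieces that are pairwise equivalent in $P_\varphi$. So by (5), infinitely many copies of $(1,1,\mu)$ may be exchanged for infinitely many of $(1,e,\mu)$, and conversely. Given $\lambda\in\Lambda(P)$, take a nonzero partial isometry $v$ of degree $\lambda$. We exchange infinitely many copies of $(1,1,1)$ successively for copies of $(1,vv^*,1)$, of $(1,v^*v,\lambda)$ and of $(1,1,\lambda)$. Doing this for each $\lambda$ proves (iii). ∎

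## §2. Almost periodic algebras.

Let $R_\Lambda$ be the infinite tensor product of copies of $M_2$ with states of eigenvalue ratio $\lambda$, each $\lambda\in\Lambda$ being used infinitely often. Its centralizer is a II$_1$ factor. It contains the hyperfinite II$_1$ factor as a tensor factor, so $(R_\Lambda)_t\cong R_\Lambda$ for all $t$. It embeds in $T_\Lambda$, since $R_\Lambda*R_\Lambda\cong T_\Lambda$ by [5], [17] and [10, Theorem B].

**Lemma 2.1.** *If $A$ is hyperfinite and almost periodic, and $\Lambda(A)\subset\Lambda$, then $A$ embeds in $R_\Lambda$.*

*Proof.* The algebra $A$ embeds in $P=(A\otimes R_\Lambda)^{\otimes\mathbf N}\rtimes S_\infty$, where $S_\infty$ is the group of finitary permutations. This algebra is injective and almost periodic, and $\Lambda(P)=\Lambda$. The group $S_\infty$ is ICC and acts ergodically on the infinite tensor product. So $L(S_\infty)\subset P_\varphi$ has trivial relative commutant in $P$, and $P_\varphi$ is a II$_1$ factor. We recall why these properties force $P\cong R_\Lambda$.

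Give $\widetilde P=P\otimes B(\ell^2(\Lambda\times\mathbf N))$ the weight $\varphi\otimes\mathrm{Tr}(h\,\cdot)$, where $h$ is multiplication by the first coordinate. The centralizer of this weight is the injective II$_\infty$ factor [4]. The algebra $\widetilde P$ is the crossed product of this centralizer by the action of $\Lambda$ given by translations, in which $\lambda$ scales the trace by $\lambda$, and the weight is the dual weight [3]. Ocneanu's theorem [16] says that any two such actions of $\Lambda$ are cocycle conjugate.

Hence $\widetilde P\cong\widetilde{R_\Lambda}$, up to a scalar multiple of the weight. Since $P$ is the corner of $\widetilde P$ by a finite projection of the centralizer, $P\cong(R_\Lambda)_t\cong R_\Lambda$. ∎

The next lemma is a free version of Haagerup's method of passing from completely positive maps to unitaries [9].

**Lemma 2.2.** *Let $A\subset R_\Lambda\subset M$, and let $\pi:A\to M$ be an embedding. There are unitaries $u_n$ in the centralizer of $M*L(\mathbf F_\infty)$ such that $\|u_n^*au_n-\pi(a)\|_2\to0$ for all $a\in A$.*

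*Proof.* Let $F_n$ be the product of the first $n$ tensor factors of $R_\Lambda$. Choose matrix units $e_{ij}$ for $F_n$ with $\varphi(e_{ij})=\delta_{ij}\mu_i$, and put $\Psi=\pi\circ E_A$. The matrix $[\Psi(e_{ij})]$ is positive, and its $(i,j)$ entry has degree $\mu_i/\mu_j$. The same is therefore true of its square root $[b_{ij}]$. With $*$-free circular elements $c_k\in L(\mathbf F_\infty)$, put
$$x_n=\sum_{j,k}\mu_k^{-1/2}\,e_{jk}\,c_k\,b_{kj}.$$
This element has degree 1. For $m\in M$, freeness gives
$$E_M(x_n^*mx_n)=\sum_{i,j,k}\mu_k^{-1}\varphi(e_{ki}me_{jk})\,b_{ki}^*b_{kj}=\Psi(E_{F_n}(m)),$$
$$E_M(x_nx_n^*)=\sum_{i,j,k}\mu_k^{-1}\varphi(b_{ki}b_{kj}^*)\,e_{ij}=\sum_{i,j}\mu_i^{-1}\varphi(\Psi(e_{ji}))\,e_{ij}=1.$$
So $x_n$ is an $M$-valued circular element, both of whose covariance maps are unital. Its $*$-moments are then those of a standard circular element. In particular $\|x_n\|=2$, and the polar part $u_n$ of $x_n$ is a unitary in the centralizer. The first formula also gives
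$$\|ax_n-x_n\pi(a)\|_2^2=2\|a\|_2^2-2\|E_{F_n}(a)\|_2^2\longrightarrow0\qquad(a\in A).$$

Let $a$ be homogeneous. Applying the last formula to $a^*$ and taking adjoints gives $\|x_n^*a-\pi(a)x_n^*\|_2\to0$. Hence $\|ay_n-y_n\pi(a)\|_2\to0$ for $y_n=x_ng(x_n^*x_n)$, where $g$ is any polynomial. The number $\|u_n-y_n\|_2$ is independent of $n$, and we can make it as small as we like by choosing $g$. Thus $\|au_n-u_n\pi(a)\|_2\to0$. This proves the lemma for homogeneous $a$, and the general case follows by density. ∎

**Proposition 2.3.** *If $A$ is hyperfinite and almost periodic, and $\Lambda(A)\subset\Lambda$, then $A*T_\Lambda\cong T_\Lambda$.*

*Proof.* Let $P=T^{(1)}*T^{(2)}*\cdots$ be a free product of copies of $T_\Lambda$, and let $M=A*P$. Let $(a_j)$ be $\|\cdot\|_2$-dense in $A$. By 2.1 there are embeddings $\rho_n:A\to R_\Lambda\subset T^{(n+1)}$. By 2.2 there is a unitary $u_n$ in the centralizer of $M_n=A*T^{(n+1)}*T^{(n+2)}*\cdots$ with
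$$\|u_n\rho_n(a_j)u_n^*-a_j\|_2<1/n\qquad(j\le n).$$
Let $\beta_n$ be the automorphism $\mathrm{id}*\operatorname{Ad}u_n$ of $M=(T^{(1)}*\cdots*T^{(n)})*M_n$.

Then $\beta_n\to\mathrm{id}$ on $P$, and $\beta_n\rho_n(a)\to a$ strongly for all $a\in A$. So every word in $A$ and the $T^{(k)}$ is a $\|\cdot\|_2$-limit of elements of $\beta_n(P)$. Lemma 1.2 gives $M\cong P\cong T_\Lambda$. ∎

## §3. Free absorption.

Let $X\subset P\subset\widetilde P$. An isomorphism $\theta:P\to\widetilde P$ is *inner on* $X$ if it agrees on $X$ with $\operatorname{Ad}u$ for some unitary $u\in\widetilde P_\varphi$.

Let $X,Y$ be almost periodic algebras satisfying (1), and let $f$ be the unit of the diffuse summand of $N=X*Y$. We call the pair $(X,Y)$ *absorbing* if some isomorphism $Nf\to Nf*L(\mathbf F_\infty)$ is inner on $Xf$ and on $Yf$.

The first lemma is not new. Its proof is the argument of [17], arranged to give the innerness that was observed in [21].

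**Lemma 3.1.** *The pair $(L(\mathbf F_2),L(\mathbf Z))$ is absorbing.*

*Proof.* Let $G=\mathbf F_2*\langle b\rangle$ and $P=L(G)$. Let $S$ be self-adjoint, free from $P$ and uniformly distributed on $[-\pi,\pi]$. Put $c=e^{iS}$ and $S_g=gSg^{-1}$ for $g\in G$. The $S_g$ are free and centered. For $h\in\mathbf R[G]$ put $s(h)=\sum h(g)S_g$, so that $\|s(h)\|_2\le\pi\|h\|_2$.

Fix $h$. On the algebraic free product $\mathcal A=\mathbf C[G]*\mathbf C[S]$, let $\delta$ be the derivation that kills $\mathbf F_2$ and $S$ and has $\delta(b)=i[s(h),b]$. Then $\delta(g)=i\,s(d(g))g$, where $d:G\to\mathbf R[G]$ is the cocycle that vanishes on $\mathbf F_2$ and has $d(b)=(1-b)h$.

**Claim 3.1a.** *There is a one-parameter group $\alpha_t$ of automorphisms of $P*W^*(S)$ that fixes $\mathbf F_2$ and $S$ and satisfies $\frac d{dt}\alpha_t(x)=\alpha_t(\delta x)$ on $\mathcal A$. Moreover $\alpha_1(b)=ubu^*$ for a unitary $u$ with $\|u-1\|_2\le\pi\|h\|_2$.*

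*Indeed,* we first show that $\varphi\circ\delta=0$. Let $\mathcal A_0$ be the algebra generated by the $S_g$. Then $\mathcal A=\sum_g\mathcal A_0g$ and $\delta(\mathcal A_0g)\subset\mathcal A_0g$, so only $\mathcal A_0$ needs to be considered. There $\delta(S_g)=i[s(d(g)),S_g]$. On any given monomial, $\delta$ is thus a finite linear combination of derivations sending one $S_g$ to $i[S_k,S_g]$, with $k\ne g$, and the other generators to 0. Such a derivation is the derivative at $t=0$ of the trace-preserving automorphisms that conjugate $S_g$ by $e^{itS_k}$ and fix the other generators. So $\varphi\circ\delta=0$.

For invertible $u$, let $\rho_u$ be the homomorphism on $\mathcal A$ that substitutes $ubu^{-1}$ for $b$. The vector field $u\mapsto i\rho_u(s(h))u$ is holomorphic and tangent to the unitary group. It is bounded and Lipschitz on a uniform neighborhood of that group. Its integral curve $u_t$ through 1 is therefore unitary, real analytic, and defined for all $t$.

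Put $\alpha_t=\rho_{u_t}$. Then $\frac d{dt}\alpha_t(x)=\alpha_t(\delta x)$, so the analytic function $\varphi(\alpha_t(x))$ has all derivatives zero at $t=0$. Hence $\alpha_t$ extends to a trace-preserving endomorphism. Uniqueness of integral curves gives $u_{r+t}=\alpha_r(u_t)u_r$, and so $\alpha_r\alpha_t=\alpha_{r+t}$. Finally $\|\dot u_t\|_2=\|s(h)\|_2$. This proves the claim.

**Claim 3.1b.** *For every $\varepsilon>0$ there are $h$ and $w\in G$ with $\|h\|_2<\varepsilon$ and $\|d(w)-1\|_2<\varepsilon$.*

*Indeed,* let $g_1,g_2,\dots$ be a free family in $\mathbf F_2$. Put $q_k=g_1bg_2\cdots bg_k$ and $w=q_mb$. Then $d(w)=Zh$, where $Z=(q_1+\dots+q_m)(1-b)$. The elements $q_1,\dots,q_m,b$ form a free family.

By the free central limit theorem, $Z/\sqrt m$ converges in $*$-moments to $z(1-b)$, with $z$ circular and free from $b$. This limit has no kernel, so the spectral distribution of $ZZ^*$ escapes to infinity as $m\to\infty$. Thus $h=Z^*(1+ZZ^*)^{-1}$ satisfies $\|h\|_2\to0$ and $\|Zh-1\|_2\to0$. Its coefficients are real. Fixing a large $m$ and truncating $h$ proves the claim.

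Differentiating $e^{-itS}\alpha_t(w)$ gives $\|\alpha_1(w)-cw\|_2\le\pi\|d(w)-1\|_2$. Follow $\alpha_1$ by the automorphism that fixes $P$ and sends $c$ to $cw^{-1}$. We obtain an automorphism that fixes $\mathbf F_2$, conjugates $b$ by a unitary as close to 1 as we wish, and sends some $w\in G$ as close to $c$ as we wish.

Now let $c_1,c_2,\dots$ be the generators of $L(\mathbf F_\infty)$. Take such an automorphism $\kappa_j$, with word $w_j$, for each of $c_1,\dots,c_n$, and let it fix the other $c_k$. Choose them in order, so that $\kappa_j$ nearly fixes $w_1,\dots,w_{j-1}$. Then $\beta_n=\kappa_1\cdots\kappa_n$ fixes $\mathbf F_2$, and we can arrange that
$$\beta_n(b)=v_nbv_n^*,\qquad\|v_n-1\|_2<2^{-n},\qquad\|\beta_n(w_j)-c_j\|_2<2^{-n}\quad(j\le n).$$
Lemma 1.2 gives an isomorphism $P\to P*L(\mathbf F_\infty)$ fixing $\mathbf F_2$. The map $\theta_k$ of that lemma conjugates $b$ by $U_k=\theta_{k-1}(v_{n_k})U_{k-1}$, where $U_0=1$. These unitaries converge, so the isomorphism is inner on $W^*(b)$. ∎

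**Lemma 3.2.** *Let $X_0\subset X$, $Y_0\subset Y$ and $N=X_0*Y_0\subset\widetilde N$. An isomorphism $\theta:N\to\widetilde N$ that is inner on $X_0$ and on $Y_0$ extends to an isomorphism*
$$X*Y\longrightarrow(X*Y)*_N\widetilde N$$
*that is inner on $X$ and on $Y$.*

*Proof.* By associativity of amalgamated free products, the target is $(X*_{X_0}\widetilde N)*_{\widetilde N}(\widetilde N*_{Y_0}Y)$. So its state vanishes on every product $n_0z_1n_1\cdots z_kn_k$, with $k\ge1$, of the following kind:

- each $n_j$ lies in $\widetilde N$, and each $z_j$ lies in $X\ominus X_0$ or in $Y\ominus Y_0$;
- $E_{X_0}(n_j)=0$ whenever $z_j$ and $z_{j+1}$ both come from $X$, and similarly for $Y$.

Let $u$ and $v$ implement $\theta$ on $X_0$ and $Y_0$. We show that $uXu^*$ and $vYv^*$ are free. It is enough to consider alternating products whose letters are conjugates of centered elements of $X_0$ or $Y_0$, or of elements of $X\ominus X_0$ or $Y\ominus Y_0$.

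If all the letters come from $X_0$ and $Y_0$, the product is the image under $\theta$ of a reduced word, and its state is zero. Otherwise regrouping gives a product of the above kind. To see this, note that between two consecutive letters from $X\ominus X_0$ stands $u^*\theta(w)u$, where $w$ is a reduced word beginning and ending in $Y_0$. For $x\in X_0$ we have $\varphi(xu^*\theta(w)u)=\varphi(xw)=0$. The same argument applies to $Y$.

Finally, $uXu^*$ and $vYv^*$ generate $\theta(N)=\widetilde N$, which contains $u$ and $v$. So they generate the whole target. ∎

**Lemma 3.3.** *Let $D\subset P\subset\widetilde P$, where $\widetilde P_\varphi$ is a* II$_1$ *factor, and let $\theta:P\to\widetilde P$ be an isomorphism. Suppose that $p$ is a full projection of $D$, and that $\theta=\operatorname{Ad}u$ on $pDp$ for a partial isometry $u\in\widetilde P_\varphi$ with $u^*u=p$. Then $\theta$ is inner on $D$. In particular, $\theta$ is inner on every atomic subalgebra.*

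*Proof.* With $v_k\in D$ as in (4), the unitary $\sum\theta(v_k)uv_k^*$ has degree 1 and implements $\theta$ on $D$. If $D$ is atomic, let $p$ be a sum of minimal projections $p_j\in D_\varphi$, one from each factor summand of $D$. Then $u$ exists because $p_j$ and $\theta(p_j)$ are equivalent in $\widetilde P_\varphi$. ∎

**Proposition 3.4.** *Every pair $(X,Y)$ of almost periodic algebras satisfying (1) is absorbing.*

*Proof.* Let $N=X*Y$, with diffuse summand $Nf$. If $X$ and $Y$ are atomic, then $Nf\cong Nf*L(\mathbf F_\infty)$ by 1.1(c), and 3.3 applies.

Otherwise we may suppose that $X=X_1\oplus X_2$, where $X_1\ne0$ is diffuse and has unit $z$. Then $z\le f$. Put $N'=(\mathbf Cz\oplus X_2)*Y$. By 1.1(a), $zNz=X_1*zN'z$, and $z$ is a full projection of $N'f$.

**Claim 3.4a.** *If $(X_1,zN'z)$ is absorbing, then so is $(X,Y)$.*

*Indeed,* put $P=Nf$ and $\widetilde P=P*L(\mathbf F_\infty)$. Both have II$_1$ factors as centralizers. By 1.3(ii) we are given an isomorphism $\theta_0:zPz\to z\widetilde Pz$ that is inner on $X_1$ and on $zN'z$.

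Choose partial isometries $w_k\in P_\varphi$ satisfying (4) for $p=z$. Choose $w_k'\in\widetilde P_\varphi$ satisfying (4) for $p=z$, with $w_k'^*w_k'=\theta_0(w_k^*w_k)$. Then
$$\theta(x)=\sum_{k,l} w_k'\,\theta_0(w_k^*xw_l)\,w_l'^*$$
is an isomorphism $P\to\widetilde P$ extending $\theta_0$. By 3.3 it is implemented on $N'f$, which contains $Yf$ and $X_2f$, by a unitary $U$ of degree 1. If $u$ implements $\theta_0$ on $X_1$, then $u+U(f-z)$ implements $\theta$ on $Xf$. This proves the claim.

We apply the claim first to $X=L(\mathbf Z)$ and a two-dimensional $Y$. Take $z$ with trace at most the smaller weight of $Y$. By [5, Theorem 4.6] and [17], $N'\cong L(\mathbf F_\infty)$, so $zN'z$ contains $L(\mathbf F_2)$. By 3.1 and 3.2 the pair $(X_1,zN'z)$ is absorbing, and hence so is $(L(\mathbf Z),Y)$.

In the general case, the centralizer of $X_1$ contains $L(\mathbf Z)$. The centralizer of $zN'z$ is nontrivial, since it contains the nonscalar element $zqz$ for any nontrivial projection $q\in Y_\varphi$. So it contains a two-dimensional algebra. By the previous paragraph and 3.2, the pair $(X_1,zN'z)$ is absorbing, and the claim finishes the proof. ∎

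**Theorem 3.5.** *Let $A$ and $B$ be hyperfinite and satisfy (1). Write $A*B=\mathcal M\oplus C$ as in (2), and let $\Lambda=\Lambda(A*B)$. If $\mathcal M_\varphi$ is a non-hyperfinite factor, then $\mathcal M\cong\mathcal M*T_\Lambda$.*

*Proof.* Let $f$ be the unit of $\mathcal M$, and let $N=A_{ap}*B_{ap}=\mathcal M_{ap}\oplus C$. As $N$ is not hyperfinite, the pair $(A_{ap},B_{ap})$ satisfies (1); here we use [5, Theorem 1.1] for the case of two two-dimensional algebras. As $\mathcal M_\varphi$ is a II$_1$ factor, $\mathcal M_{ap}$ is the diffuse summand of $N$.

By 3.4 there is an isomorphism of $N$ onto $\widetilde N=(\mathcal M_{ap}*L(\mathbf F_\infty))\oplus C$ that fixes $f$ and is inner on $A_{ap}$ and on $B_{ap}$. By 3.2 it extends to an isomorphism of $A*B$ onto
$$(A*B)*_N\widetilde N=(\mathcal M*L(\mathbf F_\infty))\oplus C.$$
Then 1.3(iii) gives $\mathcal M\cong\mathcal M*T_{\Lambda(\mathcal M)}$.

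It remains to see that $\Lambda(\mathcal M)=\Lambda$. For this it suffices that $x\mapsto xf$ be injective on $A$ and on $B$. Otherwise, say, a nontrivial central projection $z$ of $A$ would lie in $C$. For a nontrivial projection $q\in B$, the element $zqz\in C$ would then have infinite spectrum by [5, Theorem 1.1], which is impossible. ∎

## §4. Hyperfinite subalgebras of free products.

Let $M=M_1*M_2$ act on $H=L^2(M)$. We write $\hat x$ for the vector of $x\in M$ and $J$ for the modular conjugation. Put
$$N_i=(M_i)_{ap},\qquad N=N_1*N_2=M_{ap},\qquad K_i=M_i\ominus N_i.$$
We use reduced words each of whose letters is either a centered element of some $N_i$ or an element of some $K_i$.

Let $Y_i\subset H$ be the closed span of the words whose first letter is in $K_i$. Fix orthonormal bases of centered elements in $N_1$ and $N_2$. Let $W_i$ be the set of reduced words in these bases that do not end in $N_i$, the empty word included. Grouping words by their first letter from $K_1\cup K_2$ gives
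$$H\ominus L^2(N)=\bigoplus_{i=1,2}\ \bigoplus_{w\in W_i}wY_i. \tag{6}$$

**Theorem 4.1.** *Let $Q\subset M$ be a hyperfinite subalgebra, and let $q$ be the unit of $Q^c$. There are countably many homogeneous partial isometries $v_k\in M$ and indices $i(k)\in\{1,2\}$ such that*
$$\sum_kv_k^*v_k=q,\qquad v_kQv_l^*\subset\begin{cases}M_{i(k)}&\text{if } i(k)=i(l),\\ \{0\}&\text{otherwise.}\end{cases}$$

*Proof.* Write $H=L^2(M_i)\otimes H(i)$ as usual, where $H(i)$ is spanned by the words that do not begin in $M_i$. Let $\Pi_i$ be the projection onto $\hat1\otimes H(i)$. Then
$$\Pi_ia\Pi_i=\varphi(a)\Pi_i\quad(a\in M_i),\qquad(1-\Pi_1)(1-\Pi_2)=0. \tag{7}$$

Compress $B(H)$ to $B(L^2(Q))$ and use the injectivity of $Q$. This gives a conditional expectation $\Phi:B(H)\to Q$ extending $E_Q$. Averaging with an invariant mean on $\mathbf R$, we may assume that $\Phi\circ\operatorname{Ad}\Delta^{it}=\sigma_t\circ\Phi$.

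Let $B(H)$ act on the GNS space $\mathcal K$ of the state $\Omega=\varphi\circ\Phi$, with cyclic vector $\xi$. We will use three kinds of maps.

- The isometry $V:H\to\mathcal K$ given by $V\hat x=x\xi$. It intertwines the two actions of $M$.
- The unitaries $S\xi\mapsto\Delta^{it}S\Delta^{-it}\xi$. They extend $\Delta^{it}$ through $V$, commute with $\Pi_i$ and normalize $M_i$.
- For analytic $x\in Q$, the map $R_x:S\xi\mapsto Sx\xi$. It is bounded, because $\Omega(x^*S^*Sx)=\varphi(x^*\Phi(S^*S)x)$ is at most a constant times $\Omega(S^*S)$. It commutes with $B(H)$, and it extends right multiplication by $x$ through $V$.

**Claim 4.1a.** *$\Pi_i\,a\,n\,x\,\xi=0$ for all $a\in K_i$, $n\in N$ and $x\in Q$.*

*Indeed,* let $n$ be homogeneous. The functional $S\mapsto\Omega(n^*(S\otimes1)n)$ on the compact operators of $L^2(M_i)$ is positive and invariant under $\operatorname{Ad}\Delta^{it}$. It is given by a trace class operator commuting with $\Delta^{it}$. The nonzero eigenspaces of this operator are finite dimensional and invariant, so they lie in $L^2(N_i)$.

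Now $a^*\Pi_ia=S\otimes1$, where $S$ is a multiple of the projection onto the vector $\widehat{a^*}$, and this vector is orthogonal to $L^2(N_i)$. Thus $\Pi_ian\xi=0$. Since $\|n\xi\|=\|n\|_2$, this extends to all $n\in N$. Applying $R_x$ and using the density of the analytic elements proves the claim.

Define closed subspaces of $\mathcal K$ by
$$\mathcal H_i=\{\eta:\Pi_iM_i\eta=0\}\ \subset\ \mathcal K_i=\{\eta:\Pi_iN_i\eta=0\}.$$

**Claim 4.1b.** *For $\eta\in\mathcal H_i$, $\eta'\in\mathcal H_j$ and $m$ in the algebraic free product of $M_1$ and $M_2$,*
$$\langle m\eta,\eta'\rangle=\delta_{ij}\langle E_{M_i}(m)\eta,\eta'\rangle.$$
*The same holds with $\mathcal K_i$ and $N_i$ in place of $\mathcal H_i$ and $M_i$. Moreover $VY_i\subset\mathcal K_i$.*

*Indeed,* $\mathcal H_i$ is $M_i$-invariant and lies in the range of $1-\Pi_i$. In particular $\mathcal H_1\perp\mathcal H_2$. So it suffices to show that $m\eta\perp\mathcal H_1\oplus\mathcal H_2$ when $m$ is a nonempty reduced word not ending in $M_i$.

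By (7), a centered element of $M_l$ maps the range of $\Pi_l$ into the range of $1-\Pi_l$, and this lies in the range of $\Pi_{3-l}$. Let $a\in M_l$ be the first letter of $m$. By induction, $m\eta$ has the form $a\Pi_l\zeta$ and lies in the range of $1-\Pi_l$. The first property makes it orthogonal to $\mathcal H_l$, and the second to $\mathcal H_{3-l}$. The proof for $\mathcal K_i$ is identical.

Since $N_iY_i\subset Y_i$, the last assertion will follow if $\Pi_iy\xi=0$ for every word $y$ beginning in $K_i$. Write $y=y'an$, where $a\in K_j$ is the last letter of $y$ that lies in $K_1\cup K_2$. By Claim 4.1a, $an\xi$ is in the range of $1-\Pi_j$. Applying the letters of $y'$ one at a time, as above, puts $y\xi$ in the range of $1-\Pi_i$. This proves the claim.

Let $\mathcal E_i=\{\zeta\in H:V\zeta\in\mathcal H_i\}$. The three kinds of maps listed above show that this closed subspace is invariant under $M_i$, under $\Delta^{it}$, and under the right action of $Q$. By Claim 4.1b and normality,
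$$\langle m\zeta,\zeta'\rangle=\delta_{ij}\langle E_{M_i}(m)\zeta,\zeta'\rangle\qquad(m\in M,\ \zeta\in\mathcal E_i,\ \zeta'\in\mathcal E_j). \tag{8}$$

**Claim 4.1c.** *If $x\in Q\ominus Q_{ap}$, then $\hat x\in\overline{M\mathcal E_1}\oplus\overline{M\mathcal E_2}$.*

*Indeed,* $\hat x$ is orthogonal to all eigenvectors of $\Delta$. So by (6) we have $\hat x=\sum wy_{i,w}$ with $y_{i,w}\in Y_i$. Let $a\in K_i$ and $\eta\in\mathcal K$. By (7), $a\Pi_i\eta\in\mathcal K_i$.

For $w,w'\in W_i$ we have $E_{N_i}(w^*w')=\delta_{ww'}$. So by Claim 4.1b each $w\in W_i$ is isometric on $\mathcal K_i$, and the spaces $w\mathcal K_i$ ($i=1,2$, $w\in W_i$) are mutually orthogonal. Hence
$$\langle Vy_{i,w},\,a\Pi_i\eta\rangle=\langle x\xi,\,wa\Pi_i\eta\rangle=\langle\Pi_ia^*w^*x\xi,\,\eta\rangle=0,$$
by Claim 4.1a. Thus $\Pi_iK_iVy_{i,w}=0$. Since also $Vy_{i,w}\in\mathcal K_i$, we get $y_{i,w}\in\mathcal E_i$. This proves the claim.

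Replace $\mathcal E_i$ by its subspace $JqJ\mathcal E_i$. The invariance properties, (8) and Claim 4.1c all remain true. A closed subspace of $H$ invariant under $M$ and $\Delta^{it}$ has the form $JzJH$ for a projection $z\in M_\varphi$. So $\overline{M\mathcal E_i}=Jz_iJH$, where $z_1$ and $z_2$ are orthogonal subprojections of $q$. Claim 4.1c gives $x(z_1+z_2)=x$ for all $x\in Q\ominus Q_{ap}$. Hence $z_1+z_2=q$.

Fix $i$. For a homogeneous partial isometry $v$ we have $\overline{M\hat v}=Jv^*vJH$. Take a maximal family of nonzero homogeneous partial isometries $v_k$ with $\hat v_k\in\mathcal E_i$ and with mutually orthogonal initial projections.

**Claim 4.1d.** *$\sum v_k^*v_k=z_i$.*

*Indeed,* let $\mathcal E'$ be the orthogonal complement in $\mathcal E_i$ of all the spaces $M_i\hat v_k$. It suffices to show that $\mathcal E'=0$. Suppose not. The space $\mathcal E'$ is invariant under $M_i$ and $\Delta^{it}$, and $M\mathcal E'\perp M\hat v_k$ by (8). The space $\overline{M\mathcal E'}=JzJH$ contains the nonzero $\Delta^{it}$-invariant vector $\hat z$.

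Let $\mathcal W$ be the closed span of the words not ending in $M_i$. By (8), the map $\hat w\otimes\zeta\mapsto w\zeta$ is a unitary from $\mathcal W\otimes\mathcal E'$ onto $\overline{M\mathcal E'}$, and it intertwines $\Delta^{it}\otimes\Delta^{it}$ with $\Delta^{it}$. A tensor product with a nonzero invariant vector has a nonzero finite dimensional invariant subspace in each factor. So $\mathcal E'$ contains an eigenvector $\zeta\neq0$ of $\Delta$.

The vector functional of $\zeta$ on $M$ is invariant under $\sigma$ and under $E_{M_i}$. It is therefore $\varphi(h\,\cdot)$ for a positive $h$ affiliated with $(M_i)_\varphi$. Choose a nonzero spectral projection $e$ of $h$ on which $h$ is bounded and bounded below. Then $\zeta'=h^{-1/2}e\zeta\in\mathcal E'$ is an eigenvector, and $\|m\zeta'\|=\|m\hat e\|$ for all $m\in M$.

So $\hat m\mapsto m\zeta'$ is a partial isometry in the commutant of $M$, say $Jv^*J$. Since $\zeta'$ is an eigenvector, $v$ is homogeneous and $\zeta'$ is a multiple of $\hat v$. Since $M\hat v\perp M\hat v_k$ for all $k$, this contradicts maximality. The claim is proved.

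Take the union of the two families, and let $i(k)$ record the family containing $v_k$. For analytic $x\in Q$ we have $\widehat{v_kx}\in\mathcal E_{i(k)}$, and
$$\langle m\,\widehat{v_kx},\hat v_l\rangle=\deg(v_l)^{-1}\varphi(m\,v_kxv_l^*)\qquad(m\in M).$$
By (8), this vanishes for all $m$ if $i(k)\ne i(l)$, and for all $m\in M\ominus M_{i(k)}$ otherwise. This gives the required inclusion for analytic $x$, and then for all $x\in Q$ by weak density. ∎

**Lemma 4.2.** *Let $u,u'\in N$ and $x\in K_j$. If $uxu'\in M_l$, then $\bigl(u-\delta_{jl}E_{N_j}(u)\bigr)xu'=0$.*

*Proof.* The vector of $E_{N_j}(u)xu'$ lies in $Y_j$. The vector of $(u-E_{N_j}(u))xu'$ lies in the sum of the spaces $wY_j$ with $w\in W_j$ nonempty. Both facts are clear for words $u,u'$, and they follow in general from Kaplansky's density theorem. The second space is orthogonal to $Y_j$ and to $L^2(M_l)$. If $l\ne j$, then $Y_j$ is also orthogonal to $L^2(M_l)$. The lemma follows. ∎

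**Definition 4.3.** Weighted algebras $D$ and $D'$ are *$\Lambda$-equivalent* if there are a weighted algebra $L$ with $\Lambda(L)\subset\Lambda$ and full projections $p,p'\in L_\varphi$ such that $D\cong pLp$ and $D'\cong p'Lp'$. Here the corners carry the restricted functionals, without normalization. The zero algebra is allowed, and it is equivalent only to itself.

**Theorem 4.4.** *Let $A_1,A_2,B_1,B_2$ be hyperfinite algebras with $A_1*A_2\cong B_1*B_2$, and let $\Lambda=\Lambda(A_1*A_2)$. Then $A_1^c\oplus A_2^c$ and $B_1^c\oplus B_2^c$ are $\Lambda$-equivalent.*

*Proof.* Identify both free products with $M$, and let $N=M_{ap}$. Let $a_i$ and $b_j$ be the units of $A_i^c$ and $B_j^c$. We will use several times that if $yx=0$ for all $x\in B_j\ominus(B_j)_{ap}$, then $yb_j=0$.

Apply 4.1 to $Q=B_j$ in $A_1*A_2$. For $x\in B_j\ominus(B_j)_{ap}$, the element $v_kxv_l^*$ lies in $A_{i(k)}$ and has zero expectation onto $N$. So it is killed by $1-a_{i(k)}$. Multiplying by $v_l$ and summing over $l$ gives $(1-a_{i(k)})v_kx=0$. Hence $v_k=a_{i(k)}v_k$.

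In $M\otimes M_4$, with the functional $\varphi\otimes\mathrm{Tr}$, put
$$D=\operatorname{diag}(A_1^c,A_2^c,0,0),\qquad D'=\operatorname{diag}(0,0,B_1^c,B_2^c),$$
and call their units $p$ and $p'$. Place each $v_k$ obtained from $B_j$ in the matrix entry $(i(k),2+j)$. We get a family $\mathcal V$ of homogeneous partial isometries with
$$v=pvp',\qquad\sum_{v\in\mathcal V}v^*v=p',\qquad vD'v'^*\subset D\quad(v,v'\in\mathcal V).$$
Exchanging the two decompositions gives a family $\mathcal U$ with $w=p'wp$, $\sum w^*w=p$ and $wDw'^*\subset D'$.

We show that $wv\in D'$ for $w\in\mathcal U$ and $v\in\mathcal V$. The matrix $wv$ has at most one nonzero entry, say $u\in N$ in position $(2+l,2+j)$. Let $u'$ range over the entries of the products $w'v'$ in column $2+j$. Then $\sum u'^*u'=b_j$. Since $(wv)D'(w'v')^*\subset D'$, we have $uxu'^*\in B_l$ for $x\in B_j\ominus(B_j)_{ap}$. Apply 4.2 in $B_1*B_2$, multiply by $u'$ and sum. This gives $(u-\delta_{jl}E_{B_j}(u))x=0$ for all such $x$. Hence $u=ub_j=\delta_{jl}E_{B_j}(u)b_j$, which says that $wv\in D'$. By symmetry, $vw\in D$.

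It follows that for $v,v'\in\mathcal V$ and $d\in D$,
$$v^*dv'=\sum_{w,w'\in\mathcal U}(wv)^*(wdw'^*)(w'v')\in D'.$$
So the algebra $L$ generated by $D$, $D'$ and $\mathcal V$ has $pLp=D$ and $p'Lp'=D'$. It contains each $w=\sum_vv^*(vw)$. The families $\mathcal V$ and $\mathcal U$ then show that $p$ and $p'$ are full in $L$. Finally $\Lambda(L)\subset\Lambda(M)=\Lambda$. ∎

**Corollary 4.5.** *Let $A_1,A_2,B_1,B_2\ne\mathbf C$ be hyperfinite algebras with trivial centralizers. Every isomorphism $A_1*A_2\to B_1*B_2$ carries $A_1$ and $A_2$ onto $B_1$ and $B_2$, in some order.*

*Proof.* If the centralizer is trivial, a nonzero homogeneous element is a multiple of a unitary, so it has degree 1 and is a scalar. Hence $M_{ap}=\mathbf C$. By 4.1 each $B_j$ is contained in some $A_i$, and that $A_i$ in some $B_l$. Since $B_1\cap B_2=\mathbf C$, we have $l=j$. ∎

## §5. Hyperfinite algebras with arbitrary states.

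**Definition 5.1.** Let $D\ne0$ be a weighted algebra of mass $m$, with $\Lambda(D)\subset\Lambda$. Put
$$\mathcal F_\Lambda(D)=(D*T_\Lambda)_{1/m},\qquad \mathcal F_\Lambda(0)=T_\Lambda.$$
This makes sense by 1.3(i).

**Proposition 5.2.** *Write $\mathcal F=\mathcal F_\Lambda$ and $T=T_\Lambda$, and let all algebras below have their degrees in $\Lambda$.*

(i) *If $D$ and $D'$ are $\Lambda$-equivalent, then $\mathcal F(D)\cong\mathcal F(D')$.*

(ii) *$\mathcal F(D)_t\cong\mathcal F(t^{-1}D)$ for all $t>0$.*

(iii) *If $D'$ is hyperfinite and almost periodic, then $\mathcal F(D\oplus D')\cong\mathcal F(D)$.*

(iv) *If $A$ and $B$ both have mass 1, then $\mathcal F(A\oplus B)\cong A*B*T$.*

*Proof.* By 1.3(ii), $\mathcal F(pLp)\cong\mathcal F(L)$ whenever $p$ is full. This is (i).

Apply (i) to the corners of $R_\Lambda$ and use 2.3. This shows that $T_t\cong T$ for all $t$, which is (ii) for $D=0$. For $D\ne0$, (ii) holds by definition. Using 2.3 again, we see that $\mathcal F(D')\cong T$ whenever $D'$ is hyperfinite and almost periodic.

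Now let $D$ and $D'$ be arbitrary, with masses $s,s'>0$. Applying 1.1(a) twice gives
$$\mathcal F(D\oplus D')_s\cong D*\mathcal F(\mathbf C_s\oplus D')_s,$$
$$\mathcal F(\mathbf C_s\oplus D')_{s'}\cong D'*\mathcal F(\mathbf C_s\oplus\mathbf C_{s'})_{s'}\cong D'*T=\mathcal F(D')_{s'}.$$
Together these say that $\mathcal F(D\oplus D')_s\cong D*\mathcal F(D')_s$. Both (iii) and (iv) follow. ∎

**Theorem 5.3.** *Let $A$ and $B$ be hyperfinite von Neumann algebras with arbitrary faithful normal states, satisfying (1). Write $A*B=\mathcal M\oplus C$ as in (2), let $\gamma$ be the mass of $\mathcal M$, and let $\Lambda=\Lambda(A*B)$. Then*
$$\mathcal M\cong\mathcal F_\Lambda\bigl(\gamma^{-1}(A^c\oplus B^c)\bigr)$$
*if and only if $\mathcal M_\varphi$ is a non-hyperfinite factor. This condition holds in each of the following cases:*

(a) *both states are almost periodic;*

(b) *neither $A$ nor $B$ has a factor of type* III$_1$ *as a direct summand;*

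(c) *one of the centralizers $A_\varphi$, $B_\varphi$ is diffuse and the other is not $\mathbf C$.*

*Proof.* The condition is necessary by 1.3(i). Suppose that it holds, and give $\mathcal M$ its normalized state. By 5.2(iii), 5.2(iv) and 3.5,
$$\mathcal F_\Lambda(A^c\oplus B^c)\cong\mathcal F_\Lambda(A\oplus B)\cong A*B*T_\Lambda=\mathcal F_\Lambda(\gamma\mathcal M\oplus C)\cong\mathcal F_\Lambda(\gamma\mathcal M)=(\mathcal M*T_\Lambda)_{1/\gamma}\cong\mathcal M_{1/\gamma}.$$
Now amplify by $\gamma$ and use 5.2(ii).

Case (a) is 1.1(b). In case (c), apply 1.1(b) to $A_{ap}*B_{ap}$, which has no finite dimensional summand; see also [8] for a general study of this centralizer.

For case (b), recall that an algebra with trivial centralizer is $\mathbf C$ or a factor of type III$_1$ [15]. So a minimal projection of $A_\varphi$ is either minimal in $A$ or lies in a III$_1$ factor summand. Under (b), the diffuse summand of $A$ therefore has diffuse centralizer. Thus $A_{ap}$ has the same atomic summand and the same dimension as $A$, and the same is true for $B$. By 1.1(b), the finite dimensional summand of $A_{ap}*B_{ap}=\mathcal M_{ap}\oplus C$ has the same mass as $C$, so it equals $C$. Hence $\mathcal M_{ap}$ is the diffuse summand, and 1.1(b) shows that $\mathcal M_\varphi$ is a non-hyperfinite factor. ∎

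**Corollary 5.4.** *For any hyperfinite $A$ and $B$ satisfying (1), with almost periodic states,*
$$A*B\cong T_{\Lambda(A*B)}\oplus C.$$

**Theorem 5.5.** *Let $(A,B)$ and $(A',B')$ be pairs as in Theorem 5.3, and suppose that the centralizers of $\mathcal M$ and $\mathcal M'$ are non-hyperfinite factors.*

(i) *There is a state-preserving isomorphism $\mathcal M\cong\mathcal M'$ if and only if $\Lambda=\Lambda'$ and $\gamma^{-1}(A^c\oplus B^c)$ is $\Lambda$-equivalent to $\gamma'^{-1}(A'^c\oplus B'^c)$.*

(ii) *The factors $\mathcal M$ and $\mathcal M'$ are $*$-isomorphic if and only if $\Lambda=\Lambda'$ and $A^c\oplus B^c$ is $\Lambda$-equivalent to $t(A'^c\oplus B'^c)$ for some $t>0$.*

*Proof.* Let $D=\gamma^{-1}(A^c\oplus B^c)$, of mass $m$, and define $D'$ in the same way. By 5.3, $\mathcal M\cong\mathcal F_\Lambda(D)$ and $\mathcal M'\cong\mathcal F_{\Lambda'}(D')$. For $r>m$, the algebra $A_r=r^{-1}D\oplus(1-m/r)R_\Lambda$ is hyperfinite of mass 1, and $A_r^c=r^{-1}D$. By 5.2(ii) and case (c) of 5.3,
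$$\mathcal M_r\cong\mathcal F_\Lambda(r^{-1}D)\cong A_r*R_\Lambda. \tag{9}$$
The same holds for $\mathcal M'$.

We first show that, for $s,s'>0$,
$$\mathcal M_s\cong\mathcal M'_{s'}\iff\Lambda=\Lambda'\text{ and }s^{-1}D\text{ is }\Lambda\text{-equivalent to }s'^{-1}D'. \tag{10}$$
The implication from right to left is 5.2(i) and (ii). Conversely, $\Lambda=\Lambda(\mathcal M_s)=\Lambda(\mathcal M'_{s'})=\Lambda'$. Amplify both sides by the same large number and use (9). Theorem 4.4 then gives the required equivalence, after the functional of $L$ is scaled back. Taking $s=s'=1$ in (10) proves (i).

For (ii), note that $\mathcal M$ is $*$-isomorphic to all its amplifications. Indeed, if $\mathcal M$ is semifinite, then the density of $\varphi$ is affiliated with the center of $\mathcal M_\varphi$, so $\varphi$ is a trace and $\mathcal M\cong L(\mathbf F_\infty)$. Otherwise $\mathcal M$ is a factor of type III. So the condition in (ii) is sufficient, by (10).

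Conversely, suppose that $\mathcal M$ and $\mathcal M'$ are $*$-isomorphic. Then the free product in (9) is $*$-isomorphic to $\mathcal M'$. Transport the state of $\mathcal M'$ to it and apply 1.1(d). We obtain $\mathcal M_s\cong\mathcal M'_{s'}$ for some $s,s'>0$, and (10) finishes the proof. ∎

## §6. Algebras of type I.

The rigidity in Theorem 5.5 is already visible for $2\times2$ matrices over an abelian algebra. For a Borel probability measure $\mu$ on $(0,1)$, let $A_\mu=L^\infty(\mu)\otimes M_2$, with the state
$$\varphi(x)=\int\frac{x_{11}(r)+r\,x_{22}(r)}{1+r}\,d\mu(r).$$
If $\mu$ is purely atomic, then $A_\mu*L(\mathbf Z)$ depends only on the group generated by the atoms [10]. If $\mu$ has no atoms, the free product remembers the measure itself, and not only its measure class.

**Corollary 6.1.** *Let $\mu$ and $\nu$ be probability measures on $(0,1)$ without atoms. Let $B,B'\ne\mathbf C$ be hyperfinite algebras with tracial states. Then $A_\mu*B$ and $A_\nu*B'$ are factors, and they are $*$-isomorphic if and only if $\mu=\nu$.*

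*Proof.* The almost periodic part of $A_\mu$ is its diagonal subalgebra, which is diffuse and equals the centralizer. So $\Lambda=\{1\}$ and $A_\mu^c=A_\mu$. We are in case (c) of 5.3, with $C=0$. By 5.5, it suffices to show that if $A_\mu$ is $\{1\}$-equivalent to $tA_\nu$, then $\mu=\nu$.

Let $L,p,p'$ be as in 4.3. The algebra $L$ is of type I. Write $L=\int^\oplus B(H_\omega)\,d\omega$ and $\varphi=\int\mathrm{Tr}(h_\omega\,\cdot)\,d\omega$. Since $\Lambda(L)=\{1\}$, we have $L_{ap}=L_\varphi=\int^\oplus\{h_\omega\}'\,d\omega$. Fullness therefore says that, almost everywhere, every eigenvalue of $h_\omega$ occurs on the range of $p_\omega$ and also on the range of $p'_\omega$.

Both ranges are two-dimensional, and on each of them $h_\omega$ has two distinct eigenvalues. So on both ranges $h_\omega$ has the same eigenvalues $a(\omega)>b(\omega)$. The image of the measure $(a+b)\,d\omega$ under $b/a$ is $\mu$ when computed in $pLp$, and it is $t\nu$ when computed in $p'Lp'$. Hence $t=1$ and $\mu=\nu$. ∎
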